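\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Pro}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{remark}
\newtheorem{Rmk}[Theo]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\DR}{\mathrm{DR}}

\title{Cohomological dimension of the moduli spaces of $k$-differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the coherent cohomological dimension of the strata of primitive $k$-differentials of genus $g$ grows linearly in $g$, uniformly in $k\geq 1$ and in the orders of the zeroes and poles. So in large genus the strata are far from being affine, in the meromorphic case as well as in the holomorphic one. The proof combines a gluing inequality along the star graphs of Farkas and Pandharipande with an evaluation of Pixton's formula against $\lambda_g\lambda_{g-1}$.
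\end{abstract}

\maketitle

\section{Introduction}

Let $g\geq 2$, $k\geq 1$ and let $\mu=(m_1,\ldots,m_n)$ be an integer partition of $k(2g-2)$. The stratum $\HH_g^k(\mu)\subset\M_{g,n}$ consists of the complex curves $(C,p_1,\ldots,p_n)$ which carry a meromorphic $k$-differential with divisor $\sum_i m_ip_i$. Denote by $\PP_g^k(\mu)$ the union of those components on which this differential is \emph{primitive}, that is, not a power of a differential of lower order. The remaining components are primitive strata for smaller values of $k$, and $\PP_g^1(\mu)=\HH_g^1(\mu)$.

The strata are smooth and their dimensions are known \cite{Sch,BCGGMk}. Farkas and Pandharipande \cite{FP} compactified them by twisted differentials. The formula for the weighted fundamental class of this compactification, Conjecture A of \cite{FP,Sch}, was proved in \cite{HS,BHPSS}.

Much less is known about the global geometry of the open strata. A basic invariant is the \emph{cohomological dimension} $\cd U$, the largest $q$ such that $H^q(U,\mathcal F)\neq0$ for some quasi-coherent sheaf $\mathcal F$. It vanishes exactly if the coarse space of $U$ is affine.
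\begin{itemize}
\item For $k=1$ and $\mu$ holomorphic, Mondello \cite{Mon} showed that the Dolbeault cohomological dimension is at most $g$. He asked for its value, for the value of $\cd$, and whether the minimal stratum $\HH_g^1(2g-2)$ is always affine.
\item Hyperelliptic components are affine, and so are the nonvarying strata in low genus \cite{LM,Che17,Che22}. Whether all holomorphic strata are affine is listed as open in \cite{CY}.
\item If some $m_i\leq -k$, so that the flat area is infinite, the strata are stated to be affine in \cite{Che22}.
\end{itemize}

We determine the order of growth of $\cd$ for all strata at once.

\begin{Theo}\label{Theo:main}
There are constants $c>0$ and $g_0$ such that for all $g\geq g_0$, all $k\geq1$ and all $\mu$ with $\PP_g^k(\mu)\neq\emptyset$ we have
\[ cg\ \leq\ \cd \PP_g^k(\mu)\ \leq\ 3g-3 .\]
For $k=1$ the same bounds hold for every non-hyperelliptic connected component of $\HH_g^1(\mu)$.
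\end{Theo}

In particular, every affine open cover of such a stratum has more than $cg$ members, and every affine stratification in the sense of \cite{RV} has length at least $cg$. The theorem also shows that the statement of \cite{Che22} on strata of infinite area does not hold in large genus (see Remark \ref{Rmk:infinite}).

The upper bound is elementary. The main step for the lower bound is the following inequality, which says that the cohomological dimensions of minimal strata add up inside any other stratum.

\begin{Pro}\label{Pro:glue}
Assume $\PP_g^k(\mu)\neq\emptyset$. Let $h_1,\ldots,h_r\geq1$ with $r\geq 1$ and $h_1+\ldots+h_r\leq g-2$, and let $U_i$ be a connected component of $\HH^1_{h_i}(2h_i-2)$. Then there is a connected component $U$ of $\PP_g^k(\mu)$ with
\[ \cd U\ \geq\ \cd U_1+\ldots+\cd U_r .\]
If $k=1$ and the differentials of type $\mu$ have a spin parity, then $U$ can be chosen such that its parity is the sum of the parities of the $U_i$ and of a constant depending only on $\mu,h_1,\ldots,h_r$.
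\end{Pro}

To apply it, we need a single minimal stratum of positive cohomological dimension.

\begin{Pro}\label{Pro:min}
For all sufficiently large $g$, some component of $\HH_g^1(2g-2)$ is not affine.
\end{Pro}

Several of the tools are taken from earlier work. The relation between cohomological dimension and formal completions goes back to Hartshorne \cite{Har}. The graphs along which we glue are the star graphs of \cite{FP,Sch}. Intersecting divisors with Teichm\"uller curves is the method of Chen and M\"oller \cite{CM}. The evaluation against $\lambda_g\lambda_{g-1}$ is due to Faber \cite{Fab}, and relation \eqref{eqn:split} below is a special case of the splitting formula of \cite{CSS}. Other Hodge integrals on twisted double ramification cycles are studied in \cite{BR}. An earlier example of natural strata failing to be affine is the Weierstrass flag \cite{AM}.

Our constant $c$ is very small and we have not made it explicit. We prove nothing about Dolbeault cohomology. We also do not decide whether a holomorphic stratum can contain a complete curve; see \cite{Mul} for this question.

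In Section \ref{Sect:glue} we deduce Theorem \ref{Theo:main} from the two propositions and prove Proposition \ref{Pro:glue}. Section \ref{Sect:min} contains the proof of Proposition \ref{Pro:min}. A Hodge integral needed there is computed in the appendix.

\section{Estimates for the cohomological dimension}\label{Sect:glue}

In characteristic zero, a separated Deligne--Mumford stack and its coarse space have the same cohomological dimension, so we pass freely between them. We use the following standard facts on quasi-projective varieties (see \cite[Chapter III]{Har}).
\begin{enumerate}
\item[(C1)] If $Y\to X$ is affine, then $\cd Y\leq\cd X$. Equality holds if the morphism is finite and surjective.
\item[(C2)] If $\cd X=q$ and $A$ is ample, then $H^q(X,A^{-j})\neq0$ for some $j$. By the K\"unneth formula, $\cd(X\times Y)\geq\cd X+\cd Y$.
\item[(C3)] If $X$ is irreducible and not complete, then $\cd X<\dim X$.
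\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Theo:main}, assuming Propositions \ref{Pro:glue} and \ref{Pro:min}]
The stratum is closed in $\M_{g,n}$ and the forgetful map $\M_{g,n}\to\M_{g,1}$ is affine. So (C1) and (C3) give the upper bound.

Fix $h$ and a component $U_0$ of $\HH^1_h(2h-2)$ with $\cd U_0\geq1$. Let $g\geq h+5$. We apply Proposition \ref{Pro:glue} to $\lfloor (g-5)/h\rfloor$ copies of $U_0$ and one component of $\HH_3^1(4)$. This gives a component $U$ of $\PP_g^k(\mu)$ with
\[\cd U\geq\lfloor (g-5)/h\rfloor\geq 1,\]
which proves the lower bound with $c=1/(2h)$.

Now let $k=1$. Hyperelliptic components are affine: up to finite maps and the addition of marked points of order zero, they are spaces $\M_{0,m}$. Hence $U$ is not hyperelliptic. By \cite{KZ,Boi}, in large genus and up to relabelling the points, a stratum has either one non-hyperelliptic component or two, which are distinguished by their parity. The two components of $\HH_3^1(4)$ have opposite parities, so in the second case we obtain both.
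\end{proof}

The proposition also shows that the minimal strata have a well-defined growth rate, and that no other strata grow more slowly.

\begin{Cor}
The sequence $\frac1g\cd\HH_g^1(2g-2)$ converges to its supremum $\gamma>0$. As $g\to\infty$, all nonempty primitive strata satisfy $\cd\PP_g^k(\mu)\geq(\gamma-o(1))g$, uniformly in $k$ and $\mu$.
\end{Cor}
\begin{proof}
For every $h$ we have $\cd\PP_g^k(\mu)\geq\lfloor(g-2)/h\rfloor\cd\HH_h^1(2h-2)$. This applies in particular to $\HH_g^1(2g-2)$ itself.
\end{proof}

\begin{Rmk}\label{Rmk:infinite}
On $\HH_g^k(\mu)$ there is a divisor class $\eta$ with $(m_i+k)\psi_i=\eta$ for all $i$ and $k\kappa_1=(2g-2+n)\eta$. If some $m_i\leq-k$, then an ample class $\kappa_1+a\psi_i$ with $a\geq 0$ restricts to zero. The stratum is therefore quasi-affine and contains no complete curve, and this is consistent with Theorem \ref{Theo:main}. What fails in large genus is the stronger property of being affine.
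\end{Rmk}

We turn to Proposition \ref{Pro:glue}. Cohomological dimension is not semicontinuous in families, so it is not enough to find $U_1\times\ldots\times U_r$ in the boundary of $U$. We will use two further properties of this boundary locus. Its conormal directions are nef, and its formal neighbourhood in these directions is linear. The first lemma explains why this suffices.

Let $B$ be an integral projective variety and let $L_1,\ldots,L_r$ be nef line bundles on $B$. For $a\in\mathbb Z^r$ write $L^a=\bigotimes_i L_i^{a_i}$. Let $\fX$ be the completion of $\Spec_B\bigoplus_{a\geq0}L^a$ along the zero section. Its underlying space is $B$ and
\[\OO_\fX=\prod_{a\geq 0}L^a .\]
Denote by $\rho:\fX\to B$ the projection and by $T_i\subset\fX$ the Cartier divisor whose ideal is generated by $L_i$.

\begin{Lem}\label{Lem:formal}
Let $X$ be a projective variety, and let $D\subset X$ and $E\subset B$ be effective Cartier divisors. Let $f:\fX\to X$ be a morphism such that $f|_B$ is finite and
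\[f^*D=e\,(T_1+\ldots+T_r+\rho^*E)\]
for some $e\geq1$. Then $\cd(X\setminus D)\geq\cd(B\setminus E)$.
\end{Lem}
\begin{proof}
Let $q=\cd(B\setminus E)$. By (C2) there is a line bundle $G$ on $B$ with $H^q(B\setminus E,G)\neq0$. Put $\mathcal N=\rho^*G$ and $\mathcal N(*)=\varinjlim_N\mathcal N(Nf^*D)$. We have
\[\mathcal N(Nf^*D)=\prod_{a_1,\ldots,a_r\geq-eN}G\otimes L^a\otimes\OO_B(eNE).\]
The factors with $a=0$ exhibit $\varinjlim_N G(eNE)$ as a direct summand of $\mathcal N(*)$, as a sheaf of abelian groups on $B$. The cohomology of this summand is $H^*(B\setminus E,G)$. Hence
\begin{equation}\label{eqn:nonzero}
H^q(\fX,\mathcal N(*))\neq0 .
\end{equation}
It remains to identify this group with the cohomology of a quasi-coherent sheaf on $X\setminus D$.

Choose an ample line bundle $A$ on $X$ such that $A(-D)$ is globally generated. Multiplying generators by the canonical section $\sigma$ of $\OO(D)$, we obtain $s_1,\ldots,s_l\in H^0(X,A)$ such that the affine open sets $X_{s_j}$ cover $X\setminus D$. Let $\mathcal G$ be the quasi-coherent sheaf on $X$ associated with the graded module
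\[\bigoplus_{m\geq0}H^0(\fX,\mathcal N\otimes f^*A^m)\]
over $\bigoplus_m H^0(X,A^m)$.

We claim that $\mathcal N\otimes f^*A^m$ has no higher cohomology for $m\gg0$. Filter it by the powers of the ideal of $B$. The graded pieces are finite sums of the sheaves $G\otimes(f|_B)^*A^m\otimes L^a$ with $a\geq0$. Here $(f|_B)^*A$ is ample and $L^a$ is nef. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, these sheaves have no higher cohomology for $m\geq m_0$, with $m_0$ \emph{independent of $a$}. So the restrictions of $\mathcal N\otimes f^*A^m$ to the infinitesimal neighbourhoods of $B$ have no higher cohomology, and the transition maps between their global sections are surjective. The claim follows by passing to the inverse limit.

For a nonempty subset $J\subset\{1,\ldots,l\}$ put $s_J=\prod_{j\in J}s_j$ and
\[\mathcal N_J=\varinjlim_m\ \mathcal N\otimes f^*A^{m|J|},\]
where the transition maps are multiplication by $s_J$. Cohomology on the noetherian space $B$ commutes with direct limits. Thus $\mathcal N_J$ has no higher cohomology and $H^0(\fX,\mathcal N_J)=\mathcal G(X_{s_J})$. Moreover the complex
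\[0\to\mathcal N(*)\to\bigoplus_{|J|=1}\mathcal N_J\to\bigoplus_{|J|=2}\mathcal N_J\to\ldots\]
is exact. Indeed, its stalk at $b\in B$ is the \v Cech complex of the module $\mathcal N_b[1/\sigma]$ for the elements $s_j$, and these generate the unit ideal of $\OO_{\fX,b}[1/\sigma]$. Taking global sections, we find $H^q(\fX,\mathcal N(*))=H^q(X\setminus D,\mathcal G)$. Together with \eqref{eqn:nonzero} this proves the lemma.
\end{proof}

The linear structure will come from flat coordinates at the nodes. Let $U_0$ be a component of $\HH_h^1(2h-2)$ and put $\theta=2h-1$. As $\Mb_{h,1}$ has a finite cover by a projective variety, we can choose a normal projective variety $B$ with a finite morphism onto the closure of $U_0$ in $\Mb_{h,1}$. Let $\pi:\mathcal C\to B$ be the corresponding family, with section $p$. Let $B^\circ\subset B$ be the locus of smooth curves and let $L=p^*\omega_\pi$. The bundle $L$ represents the class $\psi$ and is nef.

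\begin{Lem}\label{Lem:coord}
To every generator $v$ of $L$ over an open set $V\subset B$ one can attach a formal coordinate $z_v$ along $p$, with $dz_v|_p=v$, such that
\begin{enumerate}
\item[(a)] $z_{av}=az_v$ for every unit $a$ on $V$,
\item[(b)] over $V\cap B^\circ$, the form $z_v^{\theta-1}dz_v$ is the expansion of a section $\omega_v$ of $\omega_\pi$ with divisor $(\theta-1)p$.
\end{enumerate}
\end{Lem}
\begin{proof}
Over $B^\circ$, taking the leading coefficient at $p$ identifies the line bundle $\pi_*\omega_\pi(-(\theta-1)p)$ with $L^\theta$. Let $\omega_v$ be the section corresponding to $v^\theta$. Working locally on $V$, choose an equation $u$ of $p$ with $du|_p=v$ and write
\[\omega_v=u^{\theta-1}(1+c_1u+c_2u^2+\ldots)\,du .\]
The $c_j$ are regular on $V\cap B^\circ$, and we show that they are regular on $V$.

Since $B$ is normal, it suffices to work over a discrete valuation ring $R$ of $V$, with uniformizer $\varpi$. At the point $p$ of the special fibre, the total space is regular and the special fibre is smooth. The horizontal part of the divisor of $\omega_v$ is $(\theta-1)p$. So near this point $\omega_v$ equals $\varpi^m u^{\theta-1}du$ times a unit. Comparing leading coefficients gives $m=0$, hence $c_j\in R$.

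Now let $z_v=u+O(u^2)$ be the unique power series with $z_v^\theta=\theta\int_p\omega_v$. Its coefficients are polynomials in the $c_j$. It does not depend on $u$, and it satisfies (a) and (b).
\end{proof}

Next we choose the central vertex of the star graph.

\begin{Lem}\label{Lem:center}
In the situation of Proposition \ref{Pro:glue}, put $\theta_i=2h_i-1$. There is a smooth curve $C_0$ of genus $g-\sum_ih_i$ with distinct points $p_1,\ldots,p_n,q_1,\ldots,q_r$ and a primitive $k$-differential $s_0$ with divisor
\[\sum_{j}m_jp_j-\sum_i2kh_i\,q_i ,\]
such that $s_0=(w_i^{-\theta_i-1}dw_i)^k$ for a suitable local coordinate $w_i$ at each $q_i$.
\end{Lem}
\begin{proof}
Such coordinates exist if the $k$-residues at the $q_i$ vanish \cite[Section 3]{BCGGMk}. Gendron and Tahar \cite{GT1,GT2,GT3} show that in genus at least $2$, a primitive $k$-differential exists with any prescribed orders and $k$-residues, if there is a pole of order at least $k$. The only conditions are that poles of order exactly $k$ have nonzero $k$-residue and, for $k=1$, that the residues add up to zero. We can meet these conditions with vanishing residues at the $q_i$, unless $k=1$ and the only negative entry of $\mu$ is a single $-1$. In that case $\HH^1_g(\mu)$ is empty. Points with $m_j=0$ can be added arbitrarily.
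\end{proof}

\begin{proof}[Proof of Proposition \ref{Pro:glue}]
For each $U_i$ choose $B_i,\mathcal C_i,L_i$ as before Lemma \ref{Lem:coord}. Put $B=\prod_iB_i$, pull everything back to $B$ and form $\fX$. Let $E\subset B$ be the sum of the pullbacks of the boundary divisors of the $\Mb_{h_i,1}$. Then $B\setminus E=\prod_iB_i^\circ$, and by (C1) and (C2)
\begin{equation}\label{eqn:kunneth}
\cd(B\setminus E)\geq\sum_i\cd U_i .
\end{equation}

\emph{Construction of a family over $\fX$.} Attach the marked point of $\mathcal C_i$ to the point $q_i$ of the constant curve $C_0\times B$. This gives a family of stable $n$-pointed curves of genus $g$ over $B$, whose moduli map is finite.

Let $V=\Spec R\subset B$ be an open set with generators $v_i$ of the $L_i$. Then $\OO_\fX(V)=R[[t_1,\ldots,t_r]]$, where $t_i$ is $v_i$ viewed as a function on $\fX$. Write $z_i=z_{v_i}$. We smooth the $r$ new nodes by formal plumbing with the equations
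\[z_iw_i=t_i\]
(see for instance \cite{HaSt}). Explicitly, away from these nodes we take the constant deformation in the variables $t=(t_1,\ldots,t_r)$. Near the $i$th node, a function is a pair of functions on the two punctured branches whose expansions in $R((z_i))[[t]]$ and $R((w_i))[[t]]$ come from one element of $R[[z_i,w_i,t]]/(z_iw_i-t_i)$. Sections of powers of the dualizing sheaf are described in the same way, using the generator $dz_i/z_i=-dw_i/w_i$.

If $v_i$ is multiplied by a unit, then $z_i$ and $t_i$ are multiplied by that unit, by Lemma \ref{Lem:coord}(a). So the local families glue, and we obtain a morphism $f$ from $\fX$ to the coarse space of $\Mb_{g,n}$. The new nodes have smoothing parameters $t_i$. Near all other nodes the family is pulled back from $B$. If $D$ is a Cartier divisor on the coarse space which descends from $e$ times the boundary divisor of $\Mb_{g,n}$, we therefore have
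\begin{equation}\label{eqn:bdry}
f^*D=e\,(T_1+\ldots+T_r+\rho^*E).
\end{equation}

\emph{The family lies in the closure of the stratum.} Take $V\subset B\setminus E$ nonempty. At the $i$th node we have
\[t_i^{\theta_i}\,w_i^{-\theta_i-1}dw_i=-z_i^{\theta_i-1}dz_i .\]
By Lemmas \ref{Lem:coord}(b) and \ref{Lem:center}, the $k$-differentials
\[\Big(\prod_jt_j^{\theta_j}\Big)^ks_0\ \text{ on }C_0,\qquad\Big(-\prod_{j\neq i}t_j^{\theta_j}\cdot\omega_{v_i}\Big)^k\ \text{ on }\mathcal C_i\]
glue to a section $s$ of $\omega^{k}(-\sum_jm_jp_j)$. In local trivializations, $s$ divides a power of $t_1\cdots t_r$. By Grothendieck's existence theorem, the family and the section $s$ are algebraic over $R[[t]]$. After inverting $t_1\cdots t_r$, the curves are smooth and $s$ vanishes nowhere. So the integral scheme $\Spec R[[t]][1/t_1\cdots t_r]$ maps to a component $U$ of $\HH_g^k(\mu)$.

Let $X$ be the closure of $U$ in the coarse space of $\Mb_{g,n}$. The ideal of $X$ pulls back to zero over $V$, hence on all of $\fX$, because $B$ is integral. Thus $f$ factors through $X$, and $X\setminus D$ is the coarse space of $U$. Now Lemma \ref{Lem:formal} together with \eqref{eqn:kunneth} and \eqref{eqn:bdry} gives $\cd U\geq\sum_i\cd U_i$.

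\emph{Identification of $U$.} Over a closed point of $V$, the coordinates $z_i,w_i$ converge and our family is the completion of the usual analytic plumbing family. So $U$ contains the surfaces obtained by analytic plumbing with small $t_i\neq0$. Such a surface is the union of $C_0$ and of curves $C_i\in U_i$, each with small discs removed. On each piece $s$ is a constant multiple of the given $k$-differential.

A root of $s$ would restrict to a root of $s_0$ outside the discs. This root would extend over the discs, where $s_0$ is a $k$th power. Hence $s$ is primitive.

For $k=1$, the parity is the Arf invariant of the winding numbers along a symplectic basis of homology. (If the only poles are two simple ones, one first glues the two infinite cylinders \cite{Boi}, and these lie in $C_0$.) We can choose the basis as a union of bases of the pieces. So the parity of $U$ is the sum of the parities of the $U_i$ and a term depending only on $(C_0,s_0)$. We fix $(C_0,s_0)$ once $\mu,h_1,\ldots,h_r$ are given.
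\end{proof}

\section{The minimal stratum and Pixton's formula}\label{Sect:min}

In this section we prove Proposition \ref{Pro:min}. Write $g=h+1$ with $h\geq4$ and put
\[\varepsilon=\lambda_h\lambda_{h-1}.\]
The idea is as follows. Suppose that a regular function on the minimal stratum has a pole along the divisor of irreducible nodal curves. Teichm\"uller curves bound its other pole orders in terms of this one. On the other hand, pairing with $\varepsilon$ shows that the normal bundle of the divisor is too negative for these bounds, by a factor of order $\log h$.

\subsection{Integrals over strata}

On $\Mb_{h,n}$, the class $\varepsilon$ vanishes on the complement of the locus $\M^{\mathrm{rt}}_{h,n}$ of curves with rational tails \cite{Fab}. So an integral $\int\alpha\varepsilon$ depends only on the restriction of $\alpha$ to $\M^{\mathrm{rt}}_{h,n}$. As the Hodge bundle is nef, $\varepsilon$ has nonnegative degree on every effective cycle of dimension $2h-1$ \cite{DPS}.

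Let $\delta_I$ be the divisor of curves with a rational tail carrying the markings in $I$. For $a\in\mathbb Q^n$ with $\sum_i a_i=2h-2+n$, define classes on $\M^{\mathrm{rt}}_{h,n}$ by
\[2\Theta(a)=-\kappa_1+\sum_ia_i^2\psi_i-\sum_{|I|\geq2}\Big(1+\sum_{i\in I}(a_i-1)\Big)^2\delta_I,\qquad\DR(a)=\frac{\Theta(a)^h}{h!}.\]
For integral $a$, the class $\Theta(a)$ is the pullback of the symmetric theta divisor under the section $\sum_i(a_i-1)p_i-K$ of the universal Jacobian \cite{Hain}. We use the following properties. The first two are polynomial identities in $a$, so they hold for rational $a$ as well.
\begin{enumerate}
\item[(D1)] The restriction of $\Theta(a)$ to $\delta_{\{i,j\}}$ is obtained by replacing the entries $a_i,a_j$ by the single entry $a_i+a_j-1$. If $a_n=1$, then $\Theta(a)$ is pulled back under the map forgetting the last point.
\item[(D2)] $\Theta(a)^{h+1}=0$ \cite{Hain,CJ}.
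\item[(D3)] If $\mu=(a_1-1,\ldots,a_n-1)$ is integral and has a negative entry, then $\DR(a)$, which is the restriction of Pixton's class $2^{-h}P^{h,1}_{h,\mu}$, equals the weighted sum over star graphs $H^1_{h,\mu}$. This is Conjecture A of \cite{FP,Sch}, proved in \cite{HS,BHPSS}.
\end{enumerate}

We need (D3) only for $\mu=(2h-1,-1)$, $(2h,-2)$ and $(2h,-1,-1)$. In these cases just one nontrivial star graph has rational tails. Its center has genus $0$ and carries all markings, its outlying vertex has genus $h$, and its edge has twist $2h-1$. So on $\M_{h,n}^{\mathrm{rt}}$ we have
\begin{equation}\label{eqn:star}
\DR(a)=\big[\Hb_h^1(\mu)\big]+(2h-1)\,\xi_*\big[\Mb_{0,n+1}\times\Hb^1_h(2h-2)\big],
\end{equation}
where $\xi$ is the gluing map.

Let $\beta=|B_{2h}|/(2h)!$, with $B_{2h}$ the Bernoulli number. In Proposition \ref{Pro:twopoint} we show that
\begin{equation}\label{eqn:phi}
\varphi(u):=\int_{\Mb_{h,2}}\DR(2h-u,u)\,\varepsilon=\beta\int_u^1\prod_{j=1}^{2h-1}(j-s)\,ds .
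\end{equation}
Put
\begin{align*}
P&=\varphi(-1)-\varphi(0)=\beta\int_0^1\prod_{j=1}^{2h-1}(j+s)\,ds,\\
Q&=\varphi(0)=\beta\int_0^1\prod_{j=1}^{2h-1}(j-s)\,ds .
\end{align*}

\begin{Lem}\label{Lem:integrals}
Let $Y=\Hb_h^1(2h,-1,-1)$, with markings $p,x,y$. Then
\[\int_{\Hb_h^1(2h-2)}\varepsilon=\frac Q{2h-1},\qquad\int_{\Hb_h^1(2h,-2)}\varepsilon=P,\]
\[\int_Y\delta_{\{p,x\}}\,\varepsilon=\int_Y\delta_{\{p,y\}}\,\varepsilon=0,\qquad\int_Y(\psi_x+\psi_y)\,\varepsilon=2\beta\,(2h)!\,.\]
\end{Lem}
\begin{proof}
The stratum $\HH_h^1(2h-1,-1)$ is empty by the residue theorem. So \eqref{eqn:star} for this partition gives the first formula, and for $\mu=(2h,-2)$ it then gives the second.

Now let $\mu=(2h,-1,-1)$. Each of the classes $\psi_x,\psi_y,\delta_{\{p,x\}},\delta_{\{p,y\}}$ has degree one on $\Mb_{0,4}$. So its product with $\varepsilon$ has integral $Q$ over the last term of \eqref{eqn:star}. By (D1) we have $\int\delta_{\{p,x\}}\DR(2h+1,0,0)\varepsilon=\varphi(0)=Q$, and likewise for $y$. This gives the third formula.

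For the last one, differentiate (D2) at $a=(2h+1,u,-u)$ with respect to $u$. We obtain
\begin{equation}\label{eqn:split}
\Big(u(\psi_x+\psi_y)-(2h+u)\delta_{\{p,x\}}+(2h-u)\delta_{\{p,y\}}\Big)\DR(a)=0 .
\end{equation}
By (D1) this implies
\[u\int(\psi_x+\psi_y)\DR(a)\,\varepsilon=(2h+u)\varphi(-u)-(2h-u)\varphi(u).\]
Both sides are polynomials in $u$. Their linear terms give
\[\int(\psi_x+\psi_y)\DR(2h+1,0,0)\,\varepsilon=2\varphi(0)-4h\varphi'(0)=2Q+2\beta\,(2h)!\,.\]
Subtracting the contribution $2Q$ of the star graph finishes the proof.
\end{proof}

The logarithmic factor appears in the following estimates. Write $H_m=1+\frac12+\ldots+\frac1m$. For $0\leq s\leq1$ we have
\[\prod_{j=1}^{2h-1}(j+s)\leq(2h)!\,e^{-(1-s)(H_{2h}-1)},\qquad\prod_{j=1}^{2h-1}(j-s)\leq(2h-1)!\,e^{-sH_{2h-1}}.\]
Both $H_{2h}-1$ and $H_{2h-1}$ are at least $\log h$, so
\begin{equation}\label{eqn:log}
P\leq\frac{\beta\,(2h)!}{\log h},\qquad(2h-1)\,Q\leq\frac{\beta\,(2h)!}{\log h}.
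\end{equation}

For a component $\tau$ of $\HH_h^1(2h-2)$ put $v_\tau=\int_{\overline\tau}\varepsilon$. These numbers are nonnegative and add up to $Q/(2h-1)$. The hyperelliptic component has degree $2h+2$ over the hyperelliptic locus of $\M_h$. The integral of $\varepsilon$ over the closure of that locus is $(4^h-1)|B_{2h}|/(2h\,(2h+2)!)$ by \cite{FaP}. Hence
\begin{equation}\label{eqn:hyp}
v_{\mathrm{hyp}}=\frac{(4^h-1)\,\beta}{2h(2h+1)}.
\end{equation}

\subsection{The horizontal divisor}

Let $\XX$ be the compactification of $\HH_g^1(2g-2)$ by projectivized multi-scale differentials \cite{BCGGM}. It is a smooth proper Deligne--Mumford stack of dimension $2h+1$, with normal crossing boundary and a morphism to $\Mb_{g,1}$. Its points are stable curves with a level structure, a twisted differential satisfying the global residue condition, and a class of prong-matchings, up to rescaling the levels. Nodes at which the differential has simple poles are \emph{horizontal}. The others join different levels and are \emph{vertical}.

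The boundary consists of the horizontal divisor $D_0$, whose general points have a single horizontal node, and of vertical divisors, whose general points have two levels and no horizontal node. We need the following part of the local description in \cite{BCGGM}.
\begin{enumerate}
\item[(M)] At a point with at most one vertical node, all prong-matchings are equivalent, there are no automorphisms besides those of the stable curve, and the smoothing parameters of the nodes are part of a local coordinate system on $\XX$.
\end{enumerate}
For $t\in\{1,h\}$, let $D_t$ be the union of the vertical divisors with a single node and upper component of genus $t$. The upper component carries a differential in $\HH_t^1(2t-2)$ and the lower one contains the marked point $p$. We write $D_h=\sum_\tau D_{h,\tau}$ according to the component $\tau$ which contains the upper differential.

\begin{Lem}\label{Lem:irred}
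Each connected component of $\XX$ contains exactly one irreducible component of $D_0$.
\end{Lem}
\begin{proof}
By the residue theorem a horizontal node is nonseparating. So the components of $D_0$ correspond to those of $\HH_h^1(2h,-1,-1)$ with unordered poles, and there are three of them \cite{Boi}. The stack $\XX$ also has three components \cite{KZ}. Each of these meets $D_0$, since it contains a Teichm\"uller curve with its cusps.
\end{proof}

Consider the one-cycle $\Gamma=\varepsilon\cap[D_0]$ on $\XX$, where $\varepsilon=\lambda_h\lambda_{h-1}$ is now pulled back from $\Mb_{g,1}$. If $Z$ is an effective divisor containing no component of $D_0$, then $Z\cdot\Gamma\geq0$. The same holds on each connected component of $\XX$.

\begin{Lem}\label{Lem:degrees}
We have
\[D_0\cdot\Gamma=-\beta\,(2h)!\,,\qquad D_1\cdot\Gamma=\frac P2,\qquad D_{h,\tau}\cdot\Gamma=\frac{2h-1}2\,v_\tau .\]
All other vertical divisors have degree zero on $\Gamma$.
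\end{Lem}
\begin{proof}
Let $\iota:\Mb_{h,3}\to\Mb_{g,1}$ be the map gluing $x$ to $y$. The divisor $D_0$ maps birationally onto its image, with class $\frac12\iota_*[Y]$, and $\iota^*\varepsilon=\varepsilon$. So only those points of $D_0$ matter at which normalizing a horizontal node gives a curve $(C,p,x,y)$ with rational tails. We list them.

No rational component can have $p$, $x$ and one node as its only special points. The differential on it would have a pole of order $2h+1$ at the node. The component would then lie strictly below its neighbour, which contains $y$, whereas $x$ and $y$ lie on the same level. The same applies with $x$ and $y$ exchanged.

Next, suppose that there is a rational component containing $x,y$ and a second one containing $p$. The second has poles of orders $2$ and $2h$ at its nodes, so its differential is a multiple of $z^{2h}dz/(z-1)^2$. This has nonzero residues, which violates the global residue condition.

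If $C$ is singular, two possibilities remain.
\begin{itemize}
\item There is one rational component and it contains exactly the markings $x,y$. The component of genus $h$ is an arbitrary point of $\HH^1_h(2h,-2)$. These points lie in $D_0\cap D_1$.
\item There is one rational component and it contains $p,x,y$. The component of genus $h$ is an arbitrary point of $\HH^1_h(2h-2)$. The lower differential is $z^{2h}dz/((z-x)(z-y))$, and its residues at $x$ and $y$ are opposite exactly if $x^{2h}=y^{2h}$. This leaves $2h-1$ values of $x/y$. These points lie in $D_0\cap D_h$.
\end{itemize}
In both cases the intersection is transversal by (M). Exchanging $x$ and $y$ accounts for a factor $\frac12$. With Lemma \ref{Lem:integrals}, this proves all statements about vertical divisors.

By (M), the pullback of the divisor $\delta_{\mathrm{irr}}\subset\Mb_{g,1}$ is $D_0$ plus a combination of vertical divisors with nonseparating nodes. The latter have degree zero on $\Gamma$. On $\M^{\mathrm{rt}}_{h,3}$ we have
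\[\iota^*\delta_{\mathrm{irr}}=-\psi_x-\psi_y+\delta_{\{p,x\}}+\delta_{\{p,y\}} .\]
So Lemma \ref{Lem:integrals} gives $D_0\cdot\Gamma=\frac12\int_Y\iota^*\delta_{\mathrm{irr}}\,\varepsilon=-\beta\,(2h)!$.
\end{proof}

\subsection{Teichm\"uller curves}

Let $T$ be a Teichm\"uller curve in $\HH_t^1(2t-2)$, closed up in $\Mb_{t,1}$. Its cusps are irreducible curves on which the limit differential has simple poles at all nodes. Moreover, by \cite{CM,EKZ},
\begin{equation}\label{eqn:slope}
\sigma(T):=\frac{\delta_{\mathrm{irr}}\cdot T}{(2t-1)\,\psi\cdot T}=4\pi^2c_{\mathrm{area}}(T)=12\Big(\Lambda(T)-\frac{t(t-1)}{3(2t-1)}\Big).
\end{equation}
Here $c_{\mathrm{area}}$ is the area Siegel--Veech constant and $\Lambda\leq t$ is the sum of the nonnegative Lyapunov exponents. The last equality also holds for a component $\tau$ of the stratum \cite{EKZ}, and we put $\sigma(\tau)=4\pi^2c_{\mathrm{area}}(\tau)$. We need two facts.
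\begin{enumerate}
\item[(T1)] For every proper closed subvariety $W\subset\tau$ there are Teichm\"uller curves $T_j\subset\tau$, not contained in $W$, with $\sigma(T_j)\to\sigma(\tau)$.
\end{enumerate}
Indeed, square-tiled surfaces are dense and there are only countably many orbit closures. So we can choose $T_j\not\subset W$ such that every proper orbit closure contains only finitely many of them. Then the $T_j$ equidistribute in $\tau$ \cite{EMM} and their Lyapunov exponents converge to those of $\tau$ \cite{BEW}.
\begin{enumerate}
\item[(T2)] For $t=1$ we have $\sigma=12$. For $t=h$ we have $\sigma(\tau)\leq12h$, and there is a constant $\sigma_0$, independent of $h$, with $\sigma(\tau)\leq\sigma_0$ if $\tau$ is not hyperelliptic.
\end{enumerate}
The first two statements follow from \eqref{eqn:slope}. For the last one, the constant $c_{\mathrm{area}}$ of the whole stratum is the average of the constants of its components, weighted by Masur--Veech volume. It tends to $\frac12$ as $h\to\infty$ \cite[Theorem 1.5]{CMSZ}. The odd and the even component each carry asymptotically half of the volume, by \cite[Theorems 1.5 and 1.6]{CMSZ} and the formula of \cite{AEZ} for the hyperelliptic volume. So their constants are bounded.

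Let $\XX'$ be a connected component of $\XX$ and let $F\neq0$ be a regular function on its interior. By Lemma \ref{Lem:irred} we can write
\begin{equation}\label{eqn:div}
\operatorname{div}F=Z-b\,D_0|_{\XX'}-\sum_{D'}b(D')\,D',
\end{equation}
where $D'$ runs through the irreducible vertical divisors of $\XX'$ and $Z$ is effective and contains no boundary divisor.

\begin{Lem}\label{Lem:poles}
Let $D'$ be a component of $D_t$ in $\XX'$ whose upper differentials lie in $\tau$. Then $b(D')\leq(2t-1)\,\sigma(\tau)\,b$.
\end{Lem}
\begin{proof}
The interior of $D'$ is the image of $\tau\times\tau'$ under gluing, for a component $\tau'$ of the stratum of lower differentials. Choose a point $y'\in\tau'$ such that $\tau\times\{y'\}$ does not map into $Z$. Let $T\subset\tau$ be a Teichm\"uller curve such that $T\times\{y'\}$ does not map into $Z$, and let $T'$ be the resulting complete curve in $D'$.

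All points of $T'$ have exactly one vertical node. So $T'$ meets no boundary divisors besides $D'$ and $D_0$. By (M), near $T'$ these two are the pullbacks of the corresponding boundary divisors of $\Mb_{g,1}$. Since the lower curve is constant, we get $D'\cdot T'=-\psi\cdot T$ and $D_0\cdot T'=\delta_{\mathrm{irr}}\cdot T$. Now \eqref{eqn:div} gives
\[0\leq Z\cdot T'=b\,(\delta_{\mathrm{irr}}\cdot T)-b(D')\,(\psi\cdot T).\]
Hence $b(D')\leq(2t-1)\sigma(T)\,b$, and we conclude by (T1).
\end{proof}

\subsection{Proof of Proposition \ref{Pro:min}}

Assume that all three components of $\HH_g^1(2g-2)$ are affine. Let $\XX'$ be a component of $\XX$ and let $\Gamma'$ be the part of $\Gamma$ on $\XX'$.

There is a regular function $F$ on the interior of $\XX'$ with $b>0$ in \eqref{eqn:div}. Otherwise, the coordinates of a closed embedding of the coarse space into affine space would stay bounded along an arc tending to a general point of $D_0$. The arc would then have a limit in the stratum, although its limit in $\Mb_{g,1}$ is a nodal curve.

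We have $Z\cdot\Gamma'\geq0$, and $D'\cdot\Gamma'\geq0$ for all vertical divisors $D'$. By Lemma \ref{Lem:degrees}, only the components of $D_1$ and $D_h$ can have $D'\cdot\Gamma'\neq0$. Intersecting \eqref{eqn:div} with $\Gamma'$, applying Lemma \ref{Lem:poles} and dividing by $b$, we get
\[0\leq\Big(D_0+12D_1+(2h-1)\sum_\tau\sigma(\tau)D_{h,\tau}\Big)\cdot\Gamma' .\]
We add these inequalities for the three components $\XX'$. By Lemma \ref{Lem:degrees} and (T2), the result is
\begin{align*}
2\beta\,(2h)!&\leq12P+(2h-1)^2\sum_\tau\sigma(\tau)v_\tau\\
&\leq12P+\sigma_0(2h-1)Q+12h(2h-1)^2v_{\mathrm{hyp}} .
\end{align*}
Inserting \eqref{eqn:log} and \eqref{eqn:hyp} gives
\[2\leq\frac{12+\sigma_0}{\log h}+\frac{12h\cdot4^h}{(2h)!},\]
which is false for large $h$. This proves Proposition \ref{Pro:min} and completes the proof of Theorem \ref{Theo:main}. \qed

\appendix

\section{A Hodge integral on the twisted double ramification cycle}

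Here we prove formula \eqref{eqn:phi}. We start from Faber's intersection numbers \cite{Fab} (see \cite{BS} for a proof). For $h\geq 2$ and $d_1+\ldots+d_n=h-2+n$ they read
\begin{equation}\label{eqn:faber}
\int_{\Mb_{h,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}\,\varepsilon=\frac\beta{2^{2h-1}}\cdot\frac{(2h-3+n)!}{\prod_i(2d_i-1)!!}.
\end{equation}
The formula is usually stated for positive $d_i$. With $(-1)!!=1$ it also holds if one exponent vanishes. This follows from the string equation by induction on $n$, because the numbers $2d_i-1$ for the remaining exponents add up to $2h-3+n$.

\begin{Pro}\label{Pro:twopoint}
For $h\geq2$, the polynomial $\varphi(u)=\int_{\Mb_{h,2}}\DR(2h-u,u)\,\varepsilon$ satisfies
\[\varphi(1)=0,\qquad\varphi'(u)=-\beta\prod_{j=1}^{2h-1}(j-u).\]
\end{Pro}
\begin{proof}
For $u=1$, the integrand is pulled back from $\Mb_{h,1}$ by (D1). So $\varphi(1)=0$, and from now on we can ignore summands independent of $u$. We write $\equiv$ for equality up to such summands.

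Put $a_1=2h-u$ and $a_2=u$. The coefficient of $\delta_{\{1,2\}}$ in $\Theta(a)$ does not depend on $u$, and $\psi_i\delta_{\{1,2\}}=0$. Hence
\[\varphi(u)\equiv\int_{\Mb_{h,2}}\exp\Big(\frac{a_1^2\psi_1+a_2^2\psi_2-\kappa_1}2\Big)\,\varepsilon .\]
We trade $\kappa_1$ for additional markings in the usual way \cite{KMZ}. With $S(x)=x(1-e^{x/2})$ we obtain
\[\varphi(u)\equiv\sum_{m\geq0}\frac1{m!}\int_{\Mb_{h,2+m}}e^{a_1^2\psi_1/2}\,e^{a_2^2\psi_2/2}\prod_{j=3}^{2+m}S(\psi_j)\;\varepsilon .\]
In every term which depends on $u$, at most one exponent vanishes, so \eqref{eqn:faber} applies.

The linear map $x^d\mapsto z^{2d}/(2d-1)!!$ sends $e^{a^2x/2}$ to $\cosh(az)$ and $S(x)$ to $z^2-z\sinh z$. Therefore
\begin{align*}
\varphi(u)&\equiv\frac\beta{2^{2h-1}}\sum_{m\geq0}\frac{(2h-1+m)!}{m!}\,[z^{2h}]\cosh(a_1z)\cosh(a_2z)\Big(1-\frac{\sinh z}z\Big)^m\\
&=\frac{\beta\,(2h-1)!}{2^{2h-1}}\,[z^{2h}]\cosh(a_1z)\cosh(a_2z)\Big(\frac z{\sinh z}\Big)^{2h}.
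\end{align*}
Now $2\cosh(a_1z)\cosh(a_2z)=\cosh(2hz)+\cosh((2h-2u)z)$, and $z/\sinh z$ is even. Differentiating in $u$ thus gives
\[\varphi'(u)=-\frac{\beta\,(2h-1)!}{2^{2h-1}}\operatorname*{Res}_{z=0}\frac{e^{(2h-2u)z}\,dz}{(\sinh z)^{2h}} .\]
The substitution $w=e^{2z}-1$ turns the residue into
\[2^{2h-1}\operatorname*{Res}_{w=0}\frac{(1+w)^{2h-1-u}\,dw}{w^{2h}}=2^{2h-1}\binom{2h-1-u}{2h-1},\]
and the formula for $\varphi'$ follows.
\end{proof}

\end{document}
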